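\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\setenumerate[0]{label=(\roman*)}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cj}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Rel}{\mathcal{R}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Polynomial bounds for true complexity]{Polynomial bounds for the true complexity of square-independent polynomial progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
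We determine which polynomial progressions in $\FF_p$ are controlled by correlations with polynomial phases: they are those whose linearization has linearly independent squares. For all of them we prove Kuca's conjecture on true complexity with polynomial bounds, and we evaluate the counting operator with a power-saving error. The class contains every progression of complexity 1, the progression $x, x+y, x+2y, x+y^2$, and progressions of arbitrarily large complexity. In particular, we answer a question of Leng in the complexity 1 case. As applications, subsets of $\FF_p$ lacking $x, x+y, x+y^2, x+y+y^2$ have size $O(p^{1-c})$, and those lacking $x, x+y, x+2y, x+y^2$ have size at most $p(\log p)^{-1/2+o(1)}$. The proof uses a sum-product argument in place of nilsequences.
\end{abstract}

\maketitle

\section{Introduction}

Fix $t\ge 1$ and distinct polynomials $P_0=0,P_1,\dots,P_t\in\ZZ[y]$ vanishing at $0$, and let $p$ be a large prime. By the theorem of Bergelson and Leibman \cite{BL96}, every dense subset of $\FF_p$ contains a progression
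\begin{align*}
\vec P(x,y)=(x,\; x+P_1(y),\;\dots,\; x+P_t(y))
\end{align*}
with $y\neq0$. Quantitative forms of this statement rest on estimates for the counting operator
\begin{align*}
\Lambda(f_0,\dots,f_t)=\EE_{x,y\in\FF_p}\prod_{i=0}^t f_i(x+P_i(y))
\end{align*}
on \emph{1-bounded} functions, meaning $\|f_i\|_\infty\le1$. When $P_1,\dots,P_t$ are linearly independent, Peluse \cite{Pel19} evaluated $\Lambda$ with an error $O(p^{-c})$, extending \cite{BC17,Pel18,DLS20}. Kuca \cite{Kuc21a} did the same for an arithmetic progression followed by independent polynomials of high degree.

To our knowledge, no power saving has been obtained for a progression as simple as $x,\, x+y,\, x+y^2,\, x+y+y^2$. Kuca \cite{Kuc21b} found its main term with an error $o(1)$. Leng made the error effective and asked for polynomial bounds \cite[Section 1.4]{Len24}, and he later reached quasipolynomial ones \cite{Len23}. Our first result gives a power saving for every progression of complexity 1.

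Write $P_i(y)=\sum_{a=1}^d c_{ia}y^a$. The \emph{linearization} of $\vec P$ is the system of linear forms
\begin{align*}
L_i(x,u_1,\dots,u_d)=x+c_{i1}u_1+\dots+c_{id}u_d,\qquad 0\le i\le t.
\end{align*}
An \emph{algebraic relation} is a tuple $(Q_0,\dots,Q_t)$ of rational polynomials with zero constant terms such that
\begin{align}\label{relation}
Q_0(x)+Q_1(x+P_1(y))+\dots+Q_t(x+P_t(y))=0.
\end{align}
The \emph{algebraic complexity} $s_i$ of $\vec P$ at $i$ is the largest degree of $Q_i$ in such a relation, with $s_i=0$ if $Q_i$ always vanishes. In the statements below, $c>0$ and the implied constants depend only on $\vec P$.

\begin{theorem}[Count of progressions of complexity 1]\label{count one}
If $s_i\le1$ for all $i$, then all 1-bounded $f_0,\dots,f_t:\FF_p\to\CC$ satisfy
\begin{align*}
\Lambda(f_0,\dots,f_t)=\EE_{u\in\FF_p^{d+1}}\prod_{i=0}^t f_i(L_i(u))+O(p^{-c}).
\end{align*}
\end{theorem}

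We deduce this from a result on a much larger class, named after the corresponding notion of Gowers and Wolf \cite{GW10} for linear forms.

\begin{definition}[Square independence]
The progression $\vec P$ is \emph{square independent} if the quadratic forms $L_0^2,\dots,L_t^2$ are linearly independent over $\QQ$.
\end{definition}

Equivalently, for each $i$ some polynomial of degree at most 2 on $\QQ^d$ vanishes at all the points $(c_{j1},\dots,c_{jd})$ except the $i$-th. The class contains the following progressions.
\begin{enumerate}
\item All progressions with $\max s_i\le1$, since a dependence between the $L_i^2$ restricts to a quadratic relation.
\item All progressions with four terms in which $P_1,P_2,P_3$ are not multiples of a single polynomial, for instance $x,\,x+y,\,x+2y,\,x+y^2$. Indeed, if four points are not collinear, then any three of them lie on two hyperplanes missing the fourth.
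\item The progression with the $N=\binom{d+2}{2}$ terms $x$, $x+y^a$ and $x+y^a+y^b$, where $1\le a\le b\le d$. Its relations of degree at most $m=\lfloor d/4\rfloor$ form a space of dimension at least $Nm-(m+1)(dm+1)$, which is $\gg d^3$ for large $d$. Hence $\max s_i\gg d$.
\end{enumerate}

Let $e_p(z)=e^{2\pi iz/p}$ and let $\Cj$ denote complex conjugation. For $f:\FF_p\to\CC$ and $Q\in\FF_p[x]$ put $\hat f(Q)=\EE_xf(x)e_p(-Q(x))$. The Gowers norms and the polynomial bias norms are given by
\begin{align*}
\|f\|_{U^s}^{2^s}=\EE_{x\in\FF_p,\,h\in\FF_p^s}\prod_{\omega\in\{0,1\}^s}\Cj^{|\omega|}f(x+\omega\cdot h),\qquad \|f\|_{u^s}=\max_{\deg Q<s}|\hat f(Q)|,
\end{align*}
and they satisfy $\|f\|_{u^s}\le\|f\|_{U^s}$. The next two theorems are our main results.

\begin{theorem}[True complexity of square-independent progressions]\label{main}
If $\vec P$ is square independent, then for every $0\le i\le t$ and all 1-bounded $f_0,\dots,f_t:\FF_p\to\CC$,
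\begin{align*}
|\Lambda(f_0,\dots,f_t)|\ll \|f_i\|_{u^{s_i+1}}^c+p^{-c}.
\end{align*}
\end{theorem}

Let $\Rel_p$ be the set of tuples $(Q_0,\dots,Q_t)\in\FF_p[x]^{t+1}$ with $Q_i(0)=0$ and $\deg Q_i\le s_i$ that satisfy \eqref{relation}.

\begin{theorem}[Count of square-independent progressions]\label{count}
If $\vec P$ is square independent, then there are $\gamma_0,\dots,\gamma_t\in(0,1/8]$, depending only on $\vec P$, such that all 1-bounded $f_0,\dots,f_t:\FF_p\to\CC$ satisfy
\begin{align*}
\Lambda(f_0,\dots,f_t)=\sum_{\substack{(Q_0,\dots,Q_t)\in\Rel_p\\ |\hat f_i(Q_i)|\ge p^{-\gamma_i}\text{ for all }i}}\ \prod_{i=0}^t\hat f_i(Q_i)+O(p^{-c}).
\end{align*}
\end{theorem}

No other progression is controlled by polynomial phases, even qualitatively.

\begin{theorem}[Necessity of square independence]\label{converse}
If $\vec P$ is not square independent, then there is an index $i$ and, for every large $p$, there are 1-bounded $f_0,\dots,f_t:\FF_p\to\CC$ such that $\Lambda(f_0,\dots,f_t)\gg1$ and $\|f_i\|_{u^s}\to0$ as $p\to\infty$ for every fixed $s$.
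\end{theorem}

The counting theorems give new bounds in the polynomial Szemer\'edi theorem. We say that a set \emph{lacks} a progression if it contains no instance of it with $y\ne0$.

\begin{theorem}[Sets lacking progressions]\label{density}
Let $A\subseteq\FF_p$.
\begin{enumerate}
\item Let $Q,R\in\ZZ[y]$ be linearly independent and vanish at $0$. If $A$ lacks $x,\,x+Q(y),\,x+R(y),\,x+Q(y)+R(y)$, then $|A|\ll p^{1-c}$.
\item If $A$ lacks $x,\,x+y,\,x+2y,\,x+y^3,\,x+2y^3$, then $|A|\ll p\exp(-c(\log p)^{1/12})$.
\item If $A$ lacks $x,\,x+y,\,x+2y,\,x+y^2$, then $|A|\ll p(\log\log p/\log p)^{1/2}$.
\end{enumerate}
\end{theorem}

The main technical ingredient is Theorem \ref{equidistribution}, an equidistribution result on the curve $(y,y^2,\dots,y^n)$. Roughly, it says that a quadratically structured function on $\FF_p^n$ can correlate with a polynomial phase along this curve only if it is built from global quadratic phases. Earlier arguments describe such functions by nilsequences, and the known inverse theorems over $\FF_p$ lose more than a polynomial factor. We stop the proof of the $U^3$ inverse theorem right after the Balog--Szemer\'edi--Gowers theorem, where the losses are still polynomial. The approximate homomorphisms available at that stage have a calculus that is valid at every point, so it can be restricted to a curve. Differencing first additively and then multiplicatively shows that some iterated commutator of each approximate homomorphism with scalars nearly vanishes. A sum-product argument then forces the map to be linear.

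\subsection{True complexity: the conjecture and known results}
The \emph{true complexity} of $\vec P$ at $i$ is the least $s$ such that $\Lambda(f_0,\dots,f_t)$ is small whenever the $f_j$ are 1-bounded, $\|f_i\|_{U^{s+1}}$ is small enough and $p$ is large enough. It is finite by \cite[Proposition 2.2]{Pel19}. Kuca showed that it is at least $s_i$ and conjectured equality \cite[Theorem 1.13 and Conjecture 1.12]{Kuc21b}. In particular $s_i$ is finite, and Theorem \ref{main} proves the conjecture at every index of a square-independent progression.

For linear forms the problem goes back to Gowers and Wolf \cite{GW10}, and Manners \cite{Man21} obtained polynomial bounds. For polynomial progressions, Kuca gave qualitative proofs for several families, including $x,\,x+y,\,x+2y,\,x+y^2$ \cite{Kuc21b}, and then for all progressions whose relations are spanned by homogeneous ones \cite{Kuc23}. The ergodic analogue for four terms is due to Frantzikinakis \cite{Fra08}.

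The closest quantitative results are those of Leng mentioned above and of Altman and Sawhney \cite{AS25}. The latter compare $\vec P$ with its linearization whenever the two satisfy the same relations. This covers the progressions in Theorem \ref{count one}, with an error $\exp(-c(\log\log p)^c)$. It does not cover $x,\,x+y,\,x+2y,\,x+y^2$, whose difficulty over the integers is discussed in \cite{BGS26}. Our overall scheme is Peluse's degree lowering \cite{Pel19,PP24} with a quadratic base case, as in \cite{Len24}.

We do not obtain polynomial bounds for progressions that are not square independent, such as those containing a four-term arithmetic progression. Some of these are treated with weaker bounds in \cite{Kuc21b,Kuc23,AS25}. By Theorem \ref{converse}, they have obstructions other than polynomial phases.

\subsection*{Outline of the paper}
Section \ref{preliminaries} collects standard tools. Section \ref{calculus} develops the calculus of quadratic functions and the sum-product lemma, and Section \ref{section equidistribution} proves the equidistribution result. Theorem \ref{main} is proved in Section \ref{section main}. Theorems \ref{count} and \ref{count one} and the first two parts of Theorem \ref{density} follow in Section \ref{section count}. Section \ref{section converse} proves Theorem \ref{converse}, and Section \ref{section density} proves the last part of Theorem \ref{density}.

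\section{Preliminaries}\label{preliminaries}

In Sections \ref{preliminaries}--\ref{section main} we work with a parameter $K\ge2$. A complex number is \emph{large} if its modulus is at least $K^{-O(1)}$. A subset of a finite set is \emph{large} if its density is large, and a property holds for \emph{many} elements if it holds on a large subset. The word \emph{few} means at most $K^{O(1)}$. A \emph{short combination} is a linear combination in which the moduli of the coefficients sum to at most $K^{O(1)}$.

Each statement in this language is to be read as follows. Given the exponents implicit in the hypotheses, there are exponents for which the conclusion holds, provided that $p\ge K^C$. These exponents and $C$ depend only on the given exponents, on $\vec P$, and on dimensions, degrees and integer coefficients, all of which are $O(1)$. They never depend on the functions or the elements of $\FF_p$ involved. Every proof chains together $O(1)$ such statements. Norms $\|\cdot\|_q$ are taken with respect to the uniform probability measure.

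We often use Weil's bound: $\EE_z e_p(R(z))\ll p^{-1/2}$ for every nonconstant polynomial $R$ of degree $O(1)$ in $O(1)$ variables. The next lemma follows from one application of the Cauchy--Schwarz inequality for each subgroup.

\begin{lemma}[Cauchy--Schwarz]\label{CS}
Let $Z_1,\dots,Z_m$ be subgroups of a finite abelian group $Z$. Let $F,b_1,\dots,b_m:Z\to\CC$ be 1-bounded, with $b_j$ invariant under $Z_j$. Then
\begin{align*}
\Big|\EE_{z\in Z}F(z)\prod_{j=1}^mb_j(z)\Big|^{2^m}\le\EE_{z\in Z}\,\EE_{v_1\in Z_1,\dots,v_m\in Z_m}\prod_{\omega\in\{0,1\}^m}\Cj^{|\omega|}F(z+\omega\cdot v).
\end{align*}
\end{lemma}

In particular, a large subset $H$ of a product of $m$ groups contains many \emph{boxes}. This means that for many pairs $(h^0,h^1)$, all the points $h^\omega=(h_1^{\omega_1},\dots,h_m^{\omega_m})$ lie in $H$.

\begin{lemma}[Gowers norm control, Proposition 2.2 of \cite{Pel19}]\label{PET}
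There are $s\ge2$ and $c>0$, depending only on $\vec P$, such that $|\Lambda(f_0,\dots,f_t)|\le\min_i\|f_i\|_{U^s}^c+O(p^{-c})$ for all 1-bounded $f_0,\dots,f_t$.
\end{lemma}

For each index $i$ we have $\Lambda(f_0,\dots,f_t)=\EE_xf_i(x)\DD_i(x)$, where
\begin{align*}
\DD_i(x)=\EE_y\prod_{j\ne i}f_j(x+P_j(y)-P_i(y))
\end{align*}
is the \emph{dual function}. The following manoeuvre is called stashing in \cite{Man21}.

\begin{lemma}[Stashing]\label{stashing}
Let $\mathcal F$ be a family of 1-bounded functions closed under conjugation. Suppose that whenever $\Lambda$ is large on 1-bounded functions, the function in the $i$-th place has a large inner product with a member of $\mathcal F$. If $f_0,\dots,f_t$ are 1-bounded and $\Lambda(f_0,\dots,f_t)$ is large, then it stays large when $f_i$ is replaced by a suitable member of $\mathcal F$.
\end{lemma}
\begin{proof}
Replacing $f_i$ by $\overline{\DD_i}$ gives the value $\|\DD_i\|_2^2\ge|\Lambda(f_0,\dots,f_t)|^2$. Hence $\EE_x g(x)\DD_i(x)$ is large for some $g\in\mathcal F$.
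\end{proof}

\begin{lemma}[Exhaustion]\label{exhaustion}
Let $w$ be a 1-bounded function on a finite set $X$, and put $w(E)=\EE_{h\in X}1_E(h)w(h)$. Suppose that $w(H)$ is large, and that every $E\subseteq H$ with $|w(E)|\ge|w(H)|/2$ contains a large subset of $X$ with a certain property. Then $w(E)$ is large for some $E\subseteq H$ with this property.
\end{lemma}
\begin{proof}
Remove such subsets from $H$ one at a time until the remainder $E$ has $|w(E)|<|w(H)|/2$. Few sets are removed, and their total weight has modulus at least $|w(H)|/2$.
\end{proof}

Finally, we use two facts about a finite subset $\Gamma$ of an abelian group \cite[Sections 2.5 and 6.5]{TV06}. By the Balog--Szemer\'edi--Gowers theorem, if $\Gamma$ has $K^{-O(1)}|\Gamma|^3$ additive quadruples, then some large subset $\Gamma'\subseteq\Gamma$ has $|\Gamma'+\Gamma'|\le K^{O(1)}|\Gamma'|$. By the Pl\"unnecke--Ruzsa inequality, such a set satisfies $|m\Gamma'-n\Gamma'|\le K^{O(m+n)}|\Gamma'|$.

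\section{Quasilinear maps and quadratic functions}\label{calculus}

The letters $V,V',W$ denote spaces $\FF_p^n$ with $n=O(1)$, equipped with the dot product.

\begin{definition}[Quasilinear maps]
A map $\Phi:V\to W$ is \emph{quasilinear} if $\Phi(u+v)-\Phi(u)-\Phi(v)$ takes few values. We write $\Phi\sim\Phi'$ if $\Phi-\Phi'$ takes few values. We call $\Phi$ \emph{nearly linear} if $\Phi\sim M$ for a linear map $M$.
\end{definition}

Quasilinear maps are closed under sums and under composition with linear maps on either side. They satisfy $\Phi(\cdot+a)\sim\Phi$ for every $a$, and
\begin{align}\label{integers}
\Phi(n_1u_1+\dots+n_mu_m)\sim n_1\Phi(u_1)+\dots+n_m\Phi(u_m)
\end{align}
as functions of $u_1,\dots,u_m$, for integers $m,n_j=O(1)$. For general scalars $n_j\in\FF_p$ this may fail.

\begin{lemma}\label{covering}
~
\begin{enumerate}
\item A quasilinear map $\Phi$ that is constant on a large set satisfies $\Phi\sim0$.
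\item Let $H\subseteq\FF_p$ be large, and suppose that the graph $\Gamma$ of $\phi:H\to\FF_p$ satisfies $|\Gamma+\Gamma|\le K^{O(1)}|\Gamma|$. Then $\phi$ extends to a quasilinear map on $\FF_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Ruzsa's covering argument. If $H\subseteq V$ is large, take a maximal set $X$ for which the translates $x+H$, $x\in X$, are disjoint. Then $X$ has few elements and $V=X+H-H$. Part (i) follows from \eqref{integers}.

For (ii), write each $z\notin H$ as $x+h-h'$ and set $\phi(z)=\phi(h)-\phi(h')$. The new graph lies in $\Gamma^*=\Gamma\cup((X\times\{0\})+\Gamma-\Gamma)$. Let $Y$ be the set of values of $\phi(u+v)-\phi(u)-\phi(v)$. Then
\begin{align*}
|Y||\Gamma|=|(\{0\}\times Y)+\Gamma|\le|\Gamma^*-\Gamma^*-\Gamma^*+\Gamma|\le K^{O(1)}|\Gamma|
\end{align*}
by the Pl\"unnecke--Ruzsa inequality.
\end{proof}

For $\phi:\FF_p\to\FF_p$ and $k\in\FF_p^*$ put $\partial_k\phi(x)=k^{-1}\phi(kx)-\phi(x)$. These operators commute and preserve quasilinearity. The next proof uses a familiar idea from sum-product theory \cite{BKT04}: the good scalars are approximately closed under both ring operations.

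\begin{lemma}[Sum-product lemma]\label{sum-product}
Let $\phi:\FF_p\to\FF_p$ be quasilinear. If $\partial_{k_1}\cdots\partial_{k_m}\phi$ is nearly linear for many $(k_1,\dots,k_m)\in(\FF_p^*)^m$, then $\phi$ is nearly linear.
\end{lemma}
\begin{proof}
For many $k_m$, the map $\partial_{k_m}\phi$ satisfies the hypothesis with $m-1$ in place of $m$. By induction, it therefore suffices to treat $m=1$.

Put $\phi_k(x)=\phi(kx)-k\phi(x)$, so that $\phi_k$ is nearly linear for all $k$ in a large set $E$. We have
\begin{align}\label{Leibniz}
\phi_{k+l}\sim\phi_k+\phi_l\qquad\text{and}\qquad\phi_{kl}(x)=\phi_k(lx)+k\phi_l(x).
\end{align}
For $\xi\neq 0$, the sum $\sum_{k,l\in E}e_p(\xi kl)$ has modulus at most $p^{1/2}|E|$. So every element of $\FF_p$ has at least $|E|^6/p-p^{3/2}|E|^3>0$ representations as $l_1l_2+l_3l_4+l_5l_6$ with $l_j\in E$. By \eqref{Leibniz}, for every $k\in\FF_p$ there is $\theta(k)\in\FF_p$ with $\phi_k(x)\sim\theta(k)x$, uniformly in $k$. A nonzero linear map takes $p$ values, which is not few. Hence \eqref{Leibniz} gives $\theta(k+l)=\theta(k)+\theta(l)$, and $\phi_1=0$ gives $\theta(1)=0$. Thus $\theta=0$.

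Each $\phi_k$ therefore takes few values, so $\phi_k(x)=\phi_k(x')$ for many triples $(k,x,x')$. Fix $x\ne x'$ for which this holds for many $k$, and put $z=x-x'$ and $\lambda=(\phi(x)-\phi(x'))/z$. For these $k$ we have $\phi(kx)-\phi(kx')=\lambda kz$, so $\phi(kz)-\lambda kz$ takes few values. The quasilinear map $u\mapsto\phi(u)-\lambda u$ is thus constant on a large set, and Lemma \ref{covering}(i) applies.
\end{proof}

\subsection{Quadratic functions}

The following functions take the place of two-step nilsequences with a vertical character.

\begin{definition}[Quadratic functions]
Let $\Phi:V\to V$ be quasilinear. We write $G\in\GG(\Phi)$, and call $\Phi$ a \emph{symbol} of $G:V\to\CC$, if $G$ is a short combination of functions
\begin{align}\label{generator}
u\mapsto\EE_{h\in V}\,b(h)\,b'(u+h)\,e_p(\Phi(h)\cdot u)
\end{align}
with $b,b'$ 1-bounded.
\end{definition}

Such functions satisfy $\|G\|_\infty\le K^{O(1)}$, so Lemma \ref{CS} applies to them after rescaling.

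\begin{lemma}[Symbol calculus]\label{symbols}
Let $G\in\GG(\Phi)$ and $G'\in\GG(\Phi')$ be functions on $V$.
\begin{enumerate}
\item If $\Phi\sim\Psi$, then $G\in\GG(\Psi)$. Translates of $G$ and products of $G$ with characters lie in $\GG(\Phi)$.
\item We have $\overline G\in\GG(-\Phi)$ and $GG'\in\GG(\Phi+\Phi')$.
\item If $A:V'\to V$ is linear, then $G\circ A\in\GG(A^*\Phi)$, where $A^*\Phi=A^T\circ\Phi\circ A$.
\item If $M$ is a symmetric matrix, then $e_p(\frac12u\cdot Mu)\in\GG(-M)$.
\item If $\Phi\sim0$, then $G$ is a short combination of characters.
\item If $\EE_uG(u)$ is large, then $\Phi\sim0$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to consider functions of the form \eqref{generator}. Translating $u$ only changes $b$ and $b'$. So does multiplying by $e_p(\xi\cdot u)=e_p(\xi\cdot(u+h))e_p(-\xi\cdot h)$. Splitting the average according to the value of $\Phi(h)-\Psi(h)$ now gives (i).

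The first claim in (ii) is clear. For the second, write the averaging variable of $G'$ as $h+a$, where $h$ is that of $G$. For fixed $a$ we get a function with symbol $\Phi+\Phi'(\cdot+a)\sim\Phi+\Phi'$. For (iii), write $h=Ah'+a$ with $h'\in V'$ and $a\in V$, and argue in the same way.

Part (iv) follows from $u\cdot Mu=(u+h)\cdot M(u+h)-h\cdot Mh-2Mh\cdot u$. For (v) we may take $\Phi=0$. Then \eqref{generator} is a convolution, and the moduli of its Fourier coefficients sum to at most $\|b\|_2\|b'\|_2\le1$.

In (vi), the mean of \eqref{generator} has modulus at most $\EE_h|\EE_vb'(v)e_p(\Phi(h)\cdot v)|$. By Parseval's identity, $b'$ has few large Fourier coefficients. So $\Phi$ is constant on a large set, and Lemma \ref{covering}(i) applies.
\end{proof}

Call a quasilinear map $\Phi$ \emph{realizable} if some $G\in\GG(\Phi)$ has large $L^2$ norm. Since
\begin{align*}
\EE_a\|G\cdot G'(\cdot+a)\|_2^2=\|G\|_2^2\|G'\|_2^2\qquad\text{and}\qquad\EE_a\|G(A\cdot+a)\|_2^2=\|G\|_2^2,
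\end{align*}
realizability is preserved by $\sim$, negation, sums and the operations $A^*$. In particular, if $\tau:\FF_p\to\FF_p$ is realizable, then so is the map
\begin{align*}
\tau^\sharp(h_1,h_2)=(\tau(h_2),\tau(h_1))\sim(\tau(h_1+h_2),\tau(h_1+h_2))-(\tau(h_1),0)-(0,\tau(h_2)).
\end{align*}
Functions in $\GG(\tau^\sharp)$ play the role of bilinear phases.

\begin{lemma}[Factorization]\label{factorization}
Suppose that $\Phi\sim A_1^*\Phi_1+\dots+A_m^*\Phi_m$, where the $A_j$ are linear and the $\Phi_j$ are realizable. Then every $G\in\GG(\Phi)$ is a short combination of functions $e_p(\xi\cdot u)\prod_{j}T_j(A_ju)$ with $T_j\in\GG(\Phi_j)$.
\end{lemma}
\begin{proof}
Choose $G_j\in\GG(\Phi_j)$ with large $L^2$ norm. For every $u$,
\begin{align*}
G(u)\prod_j\|G_j\|_2^2=\EE_{a_1,\dots,a_m}\Big(G(u)\prod_j\overline{G_j(A_ju+a_j)}\Big)\prod_jG_j(A_ju+a_j).
\end{align*}
By Lemma \ref{symbols}, the function in brackets has symbol $0$, so it is a short combination of characters.
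\end{proof}

The factorization has no error term. This will allow us to evaluate it on a sparse set.

\section{An equidistribution result for $y,y^2,\dots,y^n$}\label{section equidistribution}

We identify an array $(\sigma_{ab})$ of quasilinear maps $\FF_p\to\FF_p$ with the quasilinear map $h\mapsto(\sum_b\sigma_{ab}(h_b))_a$. Put $\nu(y)=(y,y^2,\dots,y^n)$.

\begin{theorem}\label{equidistribution}
Let $\Sigma=(\sigma_{ab})_{1\le a,b\le n}$ be an array of realizable maps with $\sigma_{ab}=\sigma_{ba}$. Let $G\in\GG(\Sigma)$, and let $R\in\FF_p[y]$ have degree $O(1)$. If $\EE_yG(\nu(y))e_p(R(y))$ is large, then every $\sigma_{ab}$ is nearly linear.
\end{theorem}
\begin{proof}
We use downward induction on $w=a+b$. Let $2\le w\le2n$, and suppose that $\sigma_{ab}(x)\sim\lambda_{ab}x$ whenever $a+b>w$, where $\lambda_{ab}=\lambda_{ba}$. Multiply $G$ by $e_p(\frac12\sum_{a+b>w}\lambda_{ab}u_au_b)$ and change $R$ to compensate. By Lemma \ref{symbols}, we may then assume that
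\begin{align}\label{vanishing}
\sigma_{ab}=0\qquad\text{for }a+b>w.
\end{align}

\emph{Step 1: additive differencing.} By Lemma \ref{CS}, there is a polynomial $R_1$ of degree $O(1)$ for which
\begin{align}\label{differenced}
\EE_{y\in\FF_p,\,h\in\FF_p^w}\ e_p(R_1(y,h))\prod_{\omega\in\{0,1\}^w}\Cj^{|\omega|}G(\nu(y+\omega\cdot h))
\end{align}
is large. Let $z(y,h)$ be the vector of all monomials $\mu$ in $y,h_1,\dots,h_w$ with $1\le\deg\mu\le n$. The coefficient of $\mu$ in $(y+\omega\cdot h)^{\deg\mu}$ is $N_\mu\prod_{j:\,h_j\mid\mu}\omega_j$, where $N_\mu$ is a multinomial coefficient. So $\nu(y+\omega\cdot h)=A_\omega z(y,h)$ for integer matrices $A_\omega$ with entries $O(1)$. The product in \eqref{differenced} equals $\Theta(z(y,h))$, where
\begin{align*}
\Theta(z)=\prod_\omega\Cj^{|\omega|}G(A_\omega z).
\end{align*}
By Lemma \ref{symbols} and \eqref{integers}, a symbol of $\Theta$ is the array whose $(\mu,\mu')$ entry is
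\begin{align*}
N_\mu N_{\mu'}\Big(\sum_\omega(-1)^{|\omega|}\prod_{j:\,h_j\mid\mu\mu'}\omega_j\Big)\sigma_{\deg\mu,\deg\mu'}.
\end{align*}
The sum over $\omega$ vanishes unless every $h_j$ divides $\mu\mu'$. In view of \eqref{vanishing}, the entry is zero unless $\mu\mu'=h_1\cdots h_w$.

Write $h_S=\prod_{j\in S}h_j$ for $S\subseteq\{1,\dots,w\}$. The surviving entries are those at $(h_S,h_{S^c})$ with $1\le|S|,|S^c|\le n$, and they equal
\begin{align*}
\tau_S=(-1)^w|S|!\,|S^c|!\,\sigma_{|S|,|S^c|}.
\end{align*}
The symbol of $\Theta$ is therefore a sum over unordered pairs $\{S,S^c\}$. The term of such a pair is the pullback of the realizable map $\tau_S^\sharp$ under the projection onto the coordinates $h_S,h_{S^c}$. Apply Lemma \ref{factorization} to $\Theta$, substitute $z=z(y,h)$, and use the pigeonhole principle to select one term and one value of $y$. We obtain $T_S\in\GG(\tau_S^\sharp)$ and a polynomial $R_2$ of degree $O(1)$ such that
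\begin{align}\label{multilinear}
\EE_{h\in\FF_p^w}\ e_p(R_2(h))\prod_{\{S,S^c\}}T_S(h_S,h_{S^c})\quad\text{is large.}
\end{align}

\emph{Step 2: the phase has degree at most 1 in each variable.} Fix all the variables except $h_j$. Then $(h_S,h_{S^c})$ is an affine function of $h_j$ with one coordinate constant. By Lemma \ref{symbols}, the product in \eqref{multilinear} has symbol $0$ as a function of $h_j$, so it is a short combination of characters. Suppose that $R_2$ had degree at least 2 in $h_j$. Its leading coefficient in $h_j$ vanishes for a proportion $O(1/p)$ of the other variables, so Weil's bound would make the average in \eqref{multilinear} at most $K^{O(1)}p^{-1/2}$. This is impossible. Hence $R_2$ is a linear combination of the monomials $h_S$.

\emph{Step 3: multiplicative differencing.} Let $1\le a,b\le n$ with $a+b=w$, and fix $S$ with $|S|=a$. We restrict \eqref{multilinear} to $h\in(\FF_p^*)^w$ at a cost of $K^{O(1)}/p$. Absorb the monomials $h_S$ and $h_{S^c}$ of $R_2$ into $T_S$, and call the result $T\in\GG(\tau_S^\sharp)$. Every other factor is a function of $(h_{S'},h_{S'^c})$ for some $S'\notin\{S,S^c\}$.

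For such $S'$ there are $j\in S$ and $l\notin S$ that lie both in $S'$ or both outside it. The factor is then invariant under the subgroup of $(\FF_p^*)^w$ that acts by $(h_j,h_l)\mapsto(kh_j,k^{-1}h_l)$. This subgroup sends $(h_S,h_{S^c})$ to $(kh_S,k^{-1}h_{S^c})$. Apply Lemma \ref{CS} in $(\FF_p^*)^w$ with these $m=ab$ subgroups. Since $(h_S,h_{S^c})$ is uniform on $(\FF_p^*)^2$, we find that for many $k\in(\FF_p^*)^m$ the function
\begin{align*}
(u,v)\mapsto\prod_{\omega\in\{0,1\}^m}\Cj^{|\omega|}T(k^\omega u,k^{-\omega}v),\qquad k^\omega=k_1^{\omega_1}\cdots k_m^{\omega_m},
\end{align*}
has large mean on $\FF_p^2$. By Lemma \ref{symbols}, the second coordinate of its symbol at $(x,x')$ is
\begin{align*}
\sum_\omega(-1)^{|\omega|}k^{-\omega}\tau_S(k^\omega x)=(-1)^m\partial_{k_1}\cdots\partial_{k_m}\tau_S(x).
\end{align*}
This takes few values by Lemma \ref{symbols}(vi). Lemma \ref{sum-product} shows that $\tau_S$ is nearly linear, and hence so is $\sigma_{ab}$. This closes the induction.
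\end{proof}

\section{True complexity of square-independent progressions}\label{section main}

In this section $\vec P$ is square independent. For $R\in\FF_p[x,y]$ of degree $O(1)$ we put
\begin{align*}
\Lambda_R(f_0,\dots,f_t)=\EE_{x,y}\,e_p(R(x,y))\prod_{i=0}^tf_i(x+P_i(y)).
\end{align*}

\begin{definition}[Atoms]
Let $k\ge1$. An \emph{atom of order $k$} with \emph{domain} $H\subseteq\FF_p^k$ and \emph{frequency} $\phi:H\to\FF_p$ is a function
\begin{align}\label{atom}
g(x)=\EE_{h\in\FF_p^k}1_H(h)\,b_0(h)\,e_p(\phi(h)x)\prod_{j=1}^kb_j(x,h),
\end{align}
where all the $b_j$ are 1-bounded, and for $j\ge1$ the function $b_j$ depends on $x$ and $h_j$ only through $x+h_j$.
\end{definition}

If $F$ is 1-bounded and $\|F\|_{U^{k+2}}$ is large, then $F$ has a large inner product with an atom of order $k$. Indeed, for many $h\in\FF_p^k$ the function $\prod_\omega\Cj^{|\omega|}F(x+\omega\cdot h)$ has large $U^2$ norm, and hence a large Fourier coefficient. Each factor with $\omega\ne0$ can be placed in a function $b_j$ with $\omega_j=1$.

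To \emph{shrink} an atom is to replace $H$ in \eqref{atom} by a subset. When one function in a count is an atom, the count has the form $w(H)$ of Lemma \ref{exhaustion}. We shall use that lemma to shrink atoms while keeping counts large.

\begin{proposition}\label{base}
Let $g_0,\dots,g_t$ be atoms of order 1 with domains $H_i$ and frequencies $\phi_i$. If $\Lambda_R(g_0,\dots,g_t)$ is large, then each $\phi_i$ agrees with an affine map on a large set contained in $H_i$.
\end{proposition}
\begin{proof}
We start with Gowers's argument \cite{Gow01}. Suppose that the count is still large after $H_i$ is shrunk to $E$. Then
\begin{align*}
\EE_{x,h}F(x)\,b_1(x+h)\,1_E(h)b_0(h)e_p(\phi_i(h)x)
\end{align*}
is large for some 1-bounded $F$. Remove $F$ and $b_1$ by Lemma \ref{CS}, and then average over $x$. We find that the graph of $\phi_i$ on $E$ has $K^{-O(1)}p^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem, $E$ contains a large set on which the graph has doubling constant $K^{O(1)}$. By Lemma \ref{exhaustion}, applied to each index in turn, we may assume that every $H_i$ is such a set. Extend $\phi_i$ to a quasilinear map by Lemma \ref{covering}(ii). Then $g_i\in\GG(\phi_i)$, and $\phi_i$ is realizable because $\|g_i\|_2\ge|\Lambda_R(g_0,\dots,g_t)|$.

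Let $n=d+1$ and $c_{in}=1$. Substitute $x=x_0+y^n$ and fix $x_0$ by the pigeonhole principle. Then $\EE_yG(\nu(y))e_p(R(x_0+y^n,y))$ is large, where
\begin{align*}
G(u)=\prod_{i=0}^tg_i(x_0+c_{i1}u_1+\dots+c_{in}u_n).
\end{align*}
By Lemma \ref{symbols} and \eqref{integers}, a symbol of $G$ is the symmetric array of realizable maps
\begin{align*}
\sigma_{ab}=\sum_{i=0}^tc_{ia}c_{ib}\,\phi_i.
\end{align*}
By Theorem \ref{equidistribution}, they are all nearly linear. Square independence says that the matrices $(c_{ia}c_{ib})_{a,b}$ are linearly independent over $\QQ$, and so also over $\FF_p$ for large $p$. Each $\phi_i$ is therefore a linear combination of the $\sigma_{ab}$. Thus $\phi_i(h)-\lambda_ih$ takes few values for some $\lambda_i$, and we choose its most popular value on $H_i$.
\end{proof}

A function of $h_1,\dots,h_k$ has \emph{low rank} if it is a sum of functions each of which is independent of some $h_j$. We call $\phi$ \emph{linear in $h_j$} on a set if it agrees there with $\lambda(h)h_j$ plus a function of low rank, where $\lambda$ is independent of $h_j$. The next argument is a form of the dual--difference interchange of \cite{Pel19,PP24}.

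\begin{proposition}\label{higher}
Let $g_0,\dots,g_t$ be atoms of order $k$ with domains $H_i$ and frequencies $\phi_i$. If $\Lambda_R(g_0,\dots,g_t)$ is large, then for all $i$ and $j$ the map $\phi_i$ is linear in $h_j$ on a large set contained in $H_i$.
\end{proposition}
\begin{proof}
By symmetry we may take $j=k$. Write the averaging variable of $g_i$ as $(h+a_i,z_i)$, where $h\in\FF_p^{k-1}$ is common to all $i$, and fix the $a_i\in\FF_p^{k-1}$ by the pigeonhole principle. The conclusion is invariant under translations of the first $k-1$ variables, so we may assume that $a_i=0$.

We now have an average over $x,y,h,z_0,\dots,z_t$. For $l<k$, the factors $b_l$ of all the atoms are invariant under $(x,h_l)\mapsto(x+v_l,h_l-v_l)$. Remove them by Lemma \ref{CS}. For $\omega\in\{0,1\}^{k-1}$ write $h^\omega=(h_l-\omega_lv_l)_{l<k}$. With $h$ and $v$ fixed, the remaining average over $x,y,z_0,\dots,z_t$ is $\Lambda_{R'}(g_0',\dots,g_t')$. Here $R'(x,y)=\sum_\omega(-1)^{|\omega|}R(x+\omega\cdot v,y)$, and $g_i'$ is an atom of order 1 with domain and frequency
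\begin{align*}
H_i'=\{z:(h^\omega,z)\in H_i\text{ for all }\omega\},\qquad\phi_i'(z)=\sum_\omega(-1)^{|\omega|}\phi_i(h^\omega,z).
\end{align*}
Indeed, the copies of the factor $b_k$ of $g_i$ depend only on $x+P_i(y)+z_i$, while the copies of $b_0$ and the phases $e_p(\pm\phi_i(h^\omega,z_i)\,\omega\cdot v)$ depend only on $z_i$.

This count is large for many $(h,v)$. By Proposition \ref{base}, many triples $(h,v,z)$ satisfy $z\in H_i'$ and
\begin{align*}
\sum_\omega(-1)^{|\omega|}\phi_i(h^\omega,z)=\lambda(h,v)z+\lambda'(h,v)
\end{align*}
for some functions $\lambda,\lambda'$. Fix a popular value of $h-v$. Then every term with $\omega\ne0$ is independent of some $h_l$, and $\lambda,\lambda'$ depend only on $h$. The term with $\omega=0$ is $\phi_i(h,z)$, so the claim follows.
\end{proof}

\begin{lemma}\label{gluing}
If $\phi$ is linear in each of $h_1,\dots,h_k$ on a large set $H\subseteq\FF_p^k$, then $\phi(h)-\lambda h_1\cdots h_k$ agrees with a function of low rank on a large set contained in $H$, for some $\lambda\in\FF_p$.
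\end{lemma}
\begin{proof}
Let $\mathcal B$ be the set of boxes $(h^0,h^1)$ in $H$ with $h_j^0\ne h_j^1$ for all $j$. We regard it as a large subset of $(\FF_p^2)^k$, with $j$-th coordinate $(h_j^0,h_j^1)$. On $\mathcal B$ define
\begin{align*}
\rho(h^0,h^1)=\sum_\omega(-1)^{|\omega|}\phi(h^\omega)\Big/\prod_{j=1}^k(h_j^0-h_j^1).
\end{align*}
The alternating sum annihilates functions of low rank. Linearity in $h_j$ thus shows that $\rho$ agrees on $\mathcal B$ with a function independent of the $j$-th coordinate. So $\rho$ is constant on every box in $\mathcal B$. There are many such boxes, and on fixing a popular corner we see that $\rho$ equals a constant $\lambda$ on a large subset of $\mathcal B$. It remains to fix a popular value of $h^1$.
\end{proof}

Call an atom \emph{flat} if its frequency is zero.

\begin{lemma}\label{flat}
~
\begin{enumerate}
\item If the frequency of an atom $g$ of order $k$ is $\lambda h_1\cdots h_k$ plus a function of low rank, then $g(x)=e_p(\lambda'x^{k+1})g'(x)$ for some $\lambda'\in\FF_p$ and some flat atom $g'$ of order $k$.
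\item If $g$ is a product of translates of flat atoms of order $k$, then $|\EE_xF(x)g(x)|\le\|F\|_{U^{k+1}}$ for all $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\psi(h)$ is independent of $h_j$, then $e_p(\psi(h)x)=e_p(\psi(h)(x+h_j))e_p(-\psi(h)h_j)$ can be absorbed into $b_j$ and $b_0$. Moreover,
\begin{align*}
(k+1)!\,h_1\cdots h_k\,x=\sum_{\omega\in\{0,1\}^k}(-1)^{k-|\omega|}(x+\omega\cdot h)^{k+1}+r(h)
\end{align*}
for a polynomial $r$. Every term on the right except the one with $\omega=0$ can be absorbed in the same way. This proves (i).

Translates of flat atoms are flat. A product of flat atoms is an average of flat atoms, as one sees by writing their averaging variables as shifts of a common $h$. So in (ii) we may assume that $g$ is a flat atom, and the bound follows on removing $b_0,\dots,b_k$ by Lemma \ref{CS}.
\end{proof}

\begin{proposition}[Degree lowering]\label{lowering}
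Let $s$ be as in Lemma \ref{PET}. If $f_0,\dots,f_t$ are 1-bounded and $\Lambda(f_0,\dots,f_t)$ is large, then $\|f_i\|_{u^s}$ is large for every $i$.
\end{proposition}
\begin{proof}
Put $\|f\|_{(m)}=\max_{\deg Q<s}\|f\,e_p(Q)\|_{U^m}$. We show for $m=s,s-1,\dots,2$ that a large count makes every $\|f_i\|_{(m)}$ large. The case $m=s$ follows from Lemma \ref{PET}. The case $m=2$ proves the proposition, since $\|f\|_{(2)}\le\|f\|_{u^s}^{1/2}$ for 1-bounded $f$.

Assume the claim for $m=k+2\le s$, where $k\ge1$, and fix $i$. By Lemma \ref{stashing}, any function in a large count can be replaced by $e_p(Q)g$, where $\deg Q<s$ and $g$ is an atom of order $k$. Replace each $f_j$ with $j\ne i$ by such a function $e_p(Q_j)g_j$, and keep $f_i$.

Suppose that the count remains large after the atoms $g_j$ have been shrunk in some way. Replacing $f_i$ as well for a moment, we obtain a large value of $\Lambda_R$ on atoms, for some $R$ of degree at most $sd$. So the conclusion of Proposition \ref{higher} holds for the shrunken atoms. By $kt$ applications of Lemma \ref{exhaustion} to the count containing $f_i$, we may therefore assume that the frequency of each $g_j$ is linear in every variable on its whole domain. A domain that carries a large count is a large set. Hence Lemma \ref{gluing} and $t$ further applications of Lemma \ref{exhaustion} let us assume that each frequency has the form in Lemma \ref{flat}(i).

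Since $k+1<s$, we may now modify the $Q_j$ and assume that all the $g_j$ are flat. Fix $y$ so that
\begin{align*}
\EE_xf_i(x+P_i(y))\prod_{j\ne i}e_p(Q_j(x+P_j(y)))\,g_j(x+P_j(y))
\end{align*}
is large. Lemma \ref{flat}(ii) shows that $\|f_i\|_{(k+1)}$ is large.
\end{proof}

It remains to identify the degree. For use in the next section, we allow $f_i$ to be unbounded.

\begin{proposition}\label{L2}
Suppose that $\|f_i\|_2\le1$ and that $f_j$ is 1-bounded for $j\ne i$. Then
\begin{align*}
|\Lambda(f_0,\dots,f_t)|\ll\|f_i\|_{u^{s_i+1}}^c+p^{-c}.
\end{align*}
\end{proposition}
\begin{proof}
We may assume that the count is nonzero, and we take $K=2/|\Lambda(f_0,\dots,f_t)|$. If $p<K^C$, we are done. Otherwise we must show that $\|f_i\|_{u^{s_i+1}}$ is large.

Let $j\ne i$. The polynomial $P_i-P_j$ takes each value at most $d$ times, so $|\DD_j|\le d\|f_i\|_1\le d$. Replace $f_j$ by $\overline{\DD_j}/d$, and then replace $f_i$ by the conjugate of its new dual function. By the Cauchy--Schwarz inequality the count stays large, and now all the functions are 1-bounded. Proposition \ref{lowering} shows that $\|\DD_j\|_{u^s}$ is large. Hence the original count stays large when $f_j$ is replaced by some $e_p(Q_j)$ with $\deg Q_j<s$ and $Q_j(0)=0$.

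Doing this for each $j\ne i$ in turn, we find that $\EE_xf_i(x)\EE_ye_p(R(x,y))$ is large, where
\begin{align*}
R(x,y)=\sum_{j\ne i}Q_j(x+P_j(y)-P_i(y)).
\end{align*}
If $R$ depended on $y$, Weil's bound would give $\EE_x|\EE_ye_p(R(x,y))|^2\ll1/p$, which is impossible. So $R=-Q_i(x)$ for a polynomial $Q_i$. The coefficient $\hat f_i(Q_i)$ is large, and $(Q_0,\dots,Q_t)$ solves \eqref{relation} over $\FF_p$.

In degrees below $s$, equation \eqref{relation} is a fixed linear system with integer coefficients. For large $p$, its solutions modulo $p$ are reductions of integer solutions. Hence $\deg Q_i\le s_i$.
\end{proof}

Theorem \ref{main} is a special case of Proposition \ref{L2}.

\section{An asymptotic for the count of square-independent progressions}\label{section count}

Let $\mathcal S$ be a set of at most $p^{1/3}$ polynomials of degree $O(1)$ with zero constant terms. By Weil's bound, the Gram matrix of the phases $e_p(Q)$, $Q\in\mathcal S$, has operator norm at most 2 for large $p$. Hence
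\begin{align}\label{Bessel}
\sum_{Q\in\mathcal S}|\hat f(Q)|^2\le2\|f\|_2^2\qquad\text{and}\qquad\Big\|\sum_{Q\in\mathcal S}a_Qe_p(Q)\Big\|_2^2\le2\sum_{Q\in\mathcal S}|a_Q|^2.
\end{align}

\begin{proof}[Proof of Theorem \ref{count}]
Let $c\le1$ be as in Proposition \ref{L2}. Put $\gamma_t=1/(8t+8)$ and $\gamma_{i-1}=c\gamma_i/4$, so that $\sum_{j<i}\gamma_j\le c\gamma_i/2$. Let $\mathcal S_i$ be the set of $Q$ with $Q(0)=0$, $\deg Q\le s_i$ and $|\hat f_i(Q)|\ge p^{-\gamma_i}$, and put
\begin{align*}
F_i=\sum_{Q\in\mathcal S_i}\hat f_i(Q)e_p(Q).
\end{align*}
Applying \eqref{Bessel} to subsets of $\mathcal S_i$ gives $|\mathcal S_i|\le2p^{2\gamma_i}$. Then \eqref{Bessel} and Weil's bound give
\begin{align*}
\|F_i\|_\infty\le\sum_{Q\in\mathcal S_i}|\hat f_i(Q)|\le2p^{\gamma_i},\qquad\|f_i-F_i\|_2\le3,\qquad\|f_i-F_i\|_{u^{s_i+1}}\le2p^{-\gamma_i}.
\end{align*}
Replace $f_0,f_1,\dots,f_t$ by $F_0,F_1,\dots,F_t$ in this order. By Proposition \ref{L2}, the error in step $i$ is
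\begin{align*}
\ll p^{\gamma_0+\dots+\gamma_{i-1}-c\gamma_i}\le p^{-c\gamma_i/2}.
\end{align*}
Finally, expand $\Lambda(F_0,\dots,F_t)$. The quantity $\Lambda(e_p(Q_0),\dots,e_p(Q_t))$ equals 1 on $\Rel_p$ and is $O(p^{-1/2})$ otherwise. The terms outside $\Rel_p$ thus contribute $O(p^{\gamma_0+\dots+\gamma_t-1/2})=O(p^{-3/8})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count one}]
The progression is square independent, and every element of $\Rel_p$ has the form $Q_i(x)=\xi_ix$ with $\sum_i\xi_iL_i=0$. For $u\in\FF_p^{d+1}$, replace each $f_i$ by $f_i(\cdot+L_i(u))$. This multiplies $\hat f_i(Q_i)$ by $e_p(\xi_iL_i(u))$, so the main term in Theorem \ref{count} does not change. Hence $\Lambda$ changes by $O(p^{-c})$. The average of the new counts over $u$ is the count of the linearization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}(i) and (ii)]
We first check that both progressions satisfy only linear relations. Otherwise, differentiating in $x$ produces a relation with $Q_i(z)=a_iz^2+b_iz$ and $(a_i)\ne0$. Then $\sum_ia_iL_i=0$, and $\sum_ia_iP_i^2$ lies in the span of the $P_i$. In case (i) this sum is a nonzero multiple of $QR$, and in case (ii) it is a nonzero combination of $y^2$ and $y^6$. Neither lies in the span.

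Let $\alpha=|A|/p$. Since $\Lambda(1_A,\dots,1_A)\le1/p$, Theorem \ref{count one} shows that the count of the linearization is $O(p^{-c})$. In case (i) that count is $\|1_A\|_{U^2}^4\ge\alpha^4$. In case (ii) it is
\begin{align*}
\EE_x1_A(x)\big(\EE_y1_A(x+y)1_A(x+2y)\big)^2\ge\big(\EE_{x,y}1_A(x)1_A(x+y)1_A(x+2y)\big)^2.
\end{align*}
Kelley and Meka \cite{KM23} proved that a subset of $\{1,\dots,N\}$ of density $\alpha$ contains at least $\exp(-O(\log^{12}(2/\alpha)))N^2$ three-term progressions. Both bounds follow.
\end{proof}

\section{Failure of control for the remaining progressions}\label{section converse}

The obstruction is a quadratic phase defined only on an interval.

\begin{proof}[Proof of Theorem \ref{converse}]
Suppose that $\sum_ja_jL_j^2=0$ with $a_j\in\ZZ$ and $a_i\ne0$. Let $\tilde x\in(-p/2,p/2)$ be the integer representing $x\in\FF_p$. For a small constant $\kappa>0$, put
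\begin{align*}
f_j(x)=1_{|\tilde x|\le\kappa p}\,\exp\big(2\pi\sqrt{-1}\,a_j\tilde x^2p^{-3/2}\big).
\end{align*}
Suppose that every $x_j=x+P_j(y)$ satisfies $|\tilde x_j|\le\kappa p$. The subspace $\{(L_j(u))_j:u\in\QQ^{d+1}\}$ is cut out by finitely many integer linear equations. The vector $(\tilde x_j)_j$ satisfies them modulo $p$, and hence exactly if $\kappa$ is small. So $\sum_ja_j\tilde x_j^2=0$ and $\prod_jf_j(x_j)=1$. By Weil's bound and Weyl's criterion, the points $(x,y,\dots,y^d)/p$ equidistribute modulo 1 as $p\to\infty$. Therefore $\Lambda(f_0,\dots,f_t)\gg1$.

Now let $Q\in\ZZ[n]$ have degree less than $s$ and coefficients in $[0,p)$. The polynomial $a_in^2p^{-3/2}-Q(n)/p$ has some degree $k\ge2$. Its leading coefficient $\theta$ is either $-m/p$ with $p\nmid m$, or $a_ip^{-3/2}-m/p$ with $m\in\ZZ$. In both cases $\|r\theta\|_{\mathbb R/\ZZ}\ge p^{-3/2}$ for $1\le r\le p^{1/4}$. On the other hand, if $|\hat f_i(Q)|\ge\delta$, then Weyl's inequality \cite[Lemma 4.4]{GT12} gives $1\le r\ll_s\delta^{-O_s(1)}$ with $\|r\theta\|_{\mathbb R/\ZZ}\ll_s\delta^{-O_s(1)}p^{-k}$. For fixed $\delta$ and large $p$ this is impossible.
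\end{proof}

\section{Sets lacking $x,\;x+y,\;x+2y,\;x+y^2$}\label{section density}

In this section $\vec P=(x,\,x+y,\,x+2y,\,x+y^2)$. Its relations are the tuples
\begin{align}\label{four relations}
Q_0=(2a+b)z+az^2,\qquad Q_1=-2bz-2az^2,\qquad Q_2=bz+az^2,\qquad Q_3=-2az.
\end{align}
To see that there are no others, note that the differential operator $\frac{\partial}{\partial y}(\frac{\partial}{\partial y}-\frac{\partial}{\partial x})(\frac{\partial}{\partial y}-2\frac{\partial}{\partial x})$ annihilates the first three terms of \eqref{relation}. It annihilates $Q_3(x+y^2)$ only if $\deg Q_3\le1$, by inspection of the top power of $y$. After subtracting a tuple \eqref{four relations}, we are left with a relation for $x,x+y,x+2y$, and those are linear.

We prove Theorem \ref{density}(iii) by running Bourgain's density increment argument \cite{Bou99} on the parabola $\nu(x)=(x,x^2)$. Theorem \ref{count} replaces the usual Fourier expansion. For $\xi\in\FF_p^2$ and $f:\FF_p\to\CC$ we write $\hat f(\xi)=\hat f(\xi_1x+\xi_2x^2)$. For $F:\FF_p^2\to\CC$ we write $\hat F(\xi)=\EE_uF(u)e_p(-\xi\cdot u)$.

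A \emph{Bohr set} of rank $r$ and radius $\rho\le1/2$ is a set
\begin{align*}
B=\{x\in\FF_p:\|\xi x/p\|_{\mathbb R/\ZZ}\le\rho\text{ for all }\xi\in\Xi\},\qquad|\Xi|=r.
\end{align*}
We write $B_\lambda$ for the Bohr set with the same frequencies and radius $\lambda\rho$. We call $B$ \emph{regular} if $\big||B_{1+\lambda}|/|B|-1\big|\le100r|\lambda|$ whenever $|\lambda|\le1/(100r)$. Every Bohr set has $|B|\ge\rho^rp$, and $B_\lambda$ is regular for some $\lambda\in[1/2,1]$; see \cite[Section 4.4]{TV06}. The dilate $2\cdot B$ is a Bohr set of the same rank and radius, and it is regular if $B$ is. Write $X^2=X\times X$, and put
\begin{align*}
m(B)=(p/|B|)^2,\qquad\mu_B=m(B)1_{B^2},\qquad\delta_B(z)=\EE_x1_A(x)\mu_B(\nu(x)-z)\quad(z\in\FF_p^2).
\end{align*}

Suppose that $A$ lacks $\vec P$ and has density $\alpha\ge C_0(\log\log p/\log p)^{1/2}$. By deleting elements, we may assume that $\alpha$ is at most twice this value. We fix a small absolute constant $c_0>0$, then take $C_0$ large in terms of $c_0$, and finally let $p\to\infty$.

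Put $\kappa=\alpha^4$. All the Bohr sets below have rank $r=O_{c_0}(1/\alpha)$ and radius at least $\alpha^{O_{c_0}(1/\alpha)}$. Hence $\kappa r=o(\alpha^2)$, and they have density at least $p^{-\zeta}$, where $\zeta>0$ is as small as we like if $C_0$ is large. The remaining implied constants do not depend on $c_0$.

\begin{lemma}\label{parabola}
If $B$ is regular and $B_{1-\kappa}\subseteq X\subseteq B_{1+\kappa}$, then for all $z,\xi\in\FF_p^2$,
\begin{align*}
m(B)\,\EE_x1_{X^2}(\nu(x)-z)e_p(\xi\cdot\nu(x))=\EE_u\mu_B(u-z)e_p(\xi\cdot u)+o(\alpha^2).
\end{align*}
\end{lemma}
\begin{proof}
Both $1_{X^2}$ and $1_{B^2}$ lie between the functions $F_\pm=1_{(B_{1\pm2\kappa})^2}*\mu_{B_\kappa}$, and $m(B)\EE(F_+-F_-)\ll\kappa r$ by regularity. The moduli of the Fourier coefficients of $F_\pm$ sum to at most $\|\mu_{B_\kappa}\|_2\le p^\zeta$. By Weil's bound, the averages of $F_\pm(u-z)e_p(\xi\cdot u)$ over the parabola and over the plane differ by $O(p^{\zeta-1/2})$. Use this with the given $\xi$ for $F_+$, and with $\xi=0$ for $F_+-F_-$.
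\end{proof}

\begin{proof}[Proof of Theorem \ref{density}(iii)]
\emph{Step 1: a Bohr set with no density increment.} Start with $B=\FF_p$, of rank 1 and radius $1/2$. Given a regular Bohr set $B$ of rank $r$ and radius $\rho$, put
\begin{align*}
\beta=\max_z\delta_B(z),\qquad\epsilon=c_0\beta.
\end{align*}
Call a regular Bohr set \emph{nearby} if it has rank at most $r+2$ and radius at least $\kappa^4\rho$. If some nearby $B'$ has $\max\delta_{B'}>(1+\epsilon)\beta$, replace $B$ by $B'$. Each such step lowers $1/\beta$ by at least $c_0/2$, and $\beta\le2$ by Lemma \ref{parabola}. So the process stops within $2/(c_0\alpha)$ steps, which justifies the bounds on rank and radius stated above. At the end, $\beta\ge\alpha$ and
\begin{align}\label{no increment}
\delta_{B'}(z)\le(1+\epsilon)\beta\qquad\text{for all nearby }B'\text{ and all }z.
\end{align}

Choose regular Bohr sets
\begin{align*}
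B^{(1)}=B_{\kappa_1},\qquad B^{(2)}=2\cdot B^{(1)},\qquad B^{(0)}=B^{(2)}_{\kappa_0},
\end{align*}
with $\kappa_1\in[\kappa/4,\kappa/2]$ and $\kappa_0\in[\kappa/10,\kappa/5]$. All three are nearby and lie in $B_\kappa$. If $\delta_B(z_*)=\beta$, then for each $j$,
\begin{align*}
\beta=\EE_u\EE_x1_A(x)\mu_B(\nu(x)-z_*)\mu_{B^{(j)}}(\nu(x)-u)\le m(B)\,\EE_u1_{(B_{1+\kappa})^2}(u-z_*)\delta_{B^{(j)}}(u).
\end{align*}
So each $\delta_{B^{(j)}}$ has mean at least $(1-\epsilon/3)\beta$ on $z_*+(B_{1+\kappa})^2$. Summing over $j$ and using \eqref{no increment}, we find $z$ with $\delta_{B^{(j)}}(z)\ge(1-3\epsilon)\beta$ for $j=0,1,2$. Define
\begin{align*}
\chi_j(x)=\mu_{B^{(j)}}(\nu(x)-z),\qquad g_j=(1_A-\beta)\chi_j,\qquad m=m(B^{(1)})=m(B^{(2)}).
\end{align*}

\emph{Step 2: Fourier estimates.} Let $B^*\subseteq B^{(j)}_\kappa$ be nearby, and let $\Omega=\{\xi:|\widehat{\mu_{B^*}}(\xi)|\ge1/2\}$. We claim that
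\begin{align}\label{flatness}
\max_{\xi\in\Omega}|\hat g_j(\xi)|\ll\epsilon\beta\qquad\text{and}\qquad\sum_{\xi\in\Omega}|\hat g_j(\xi)|^2\ll\epsilon\beta^2m(B^{(j)}).
\end{align}
Put $F(u)=\EE_xg_j(x)\mu_{B^*}(\nu(x)-u)$, so that $\hat F=\hat g_j\widehat{\mu_{B^*}}$. This function is supported on $z+(B^{(j)}_{1+\kappa})^2$. By \eqref{no increment} and Lemma \ref{parabola}, we have $|F|\le3\beta m(B^{(j)})$ everywhere and $F\le2\epsilon\beta m(B^{(j)})$ on $z+(B^{(j)}_{1-\kappa})^2$. So the positive part of $F$ has mean $O(\epsilon\beta)$. Since $\EE F=\EE g_j\ge-4\epsilon\beta$, it follows that $\|F\|_1\ll\epsilon\beta$ and $\|F\|_2^2\ll\epsilon\beta^2m(B^{(j)})$. This proves \eqref{flatness}.

Given $\xi$, adjoin $\xi_1,\xi_2$ to the frequencies of $B^{(0)}$ and multiply its radius by a suitable factor in $[\kappa/2,\kappa]$. This gives a nearby $B^*$ with $\xi\in\Omega$. Hence
\begin{align}\label{uniform}
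|\hat g_0(\xi)|\ll\epsilon\beta\qquad\text{for all }\xi\in\FF_p^2.
\end{align}

\emph{Step 3: the main term.} Put $f_0=1_A\chi_0$ and $f_1(x)=m1_A(x)1_{X^2}(\nu(x)-z)$, where $X=B^{(1)}_{1-\kappa}$. By Step 1 and Lemma \ref{parabola}, both functions have mean in $[\beta/2,2\beta]$. Also $\|f_1\|_2^2,\|g_2\|_2^2\ll\beta m$.

Suppose that $f_0(x)f_1(x+y)f_0(x+y^2)\ne0$. Then $y^2\in B^{(0)}-B^{(0)}$, and so
\begin{align*}
\nu(x+2y)-z=2(\nu(x+y)-z)-(\nu(x)-z)+(0,2y^2)\in(B^{(2)})^2.
\end{align*}
Thus $\chi_2(x+2y)=m$. All our functions are $O(p^{2\zeta})$, so Theorem \ref{count one} for $x,\,x+y,\,x+y^2$ gives
\begin{align*}
\Lambda(f_0,f_1,\chi_2,f_0)=m\big((\EE f_0)^2\,\EE f_1+O(p^{6\zeta-c})\big)\ge m\beta^3/10.
\end{align*}
Since $A$ lacks $\vec P$, we have $\Lambda(f_0,f_1,1_A\chi_2,f_0)\le p^{8\zeta-1}$. Therefore
\begin{align}\label{lower}
|\Lambda(f_0,f_1,g_2,f_0)|\ge m\beta^4/20.
\end{align}

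\emph{Step 4: the contradiction.} Apply Theorem \ref{count} to the rescaled functions, and use $|\hat f_0(Q_3)|\le2\beta$. By \eqref{four relations},
\begin{align*}
|\Lambda(f_0,f_1,g_2,f_0)|\le2\beta\sum_{(a,b)\in\mathcal S}|\hat f_0(2a+b,a)|\,|\hat f_1(-2b,-2a)|\,|\hat g_2(b,a)|+O(p^{8\zeta-c})
\end{align*}
for some set $\mathcal S\subseteq\FF_p^2$. By \eqref{Bessel}, $\mathcal S$ has at most $2p^{1/4}$ elements, and the sums of $|\hat f_1(-2b,-2a)|^2$ and of $|\hat g_2(b,a)|^2$ over it are $O(\beta m)$.

If $|\hat\chi_0(2a+b,a)|\le\epsilon$, then $|\hat f_0(2a+b,a)|\ll\epsilon\beta$ by \eqref{uniform}. By the Cauchy--Schwarz inequality, these terms contribute $O(\epsilon\beta^3m)$.

For the other terms, Lemma \ref{parabola} gives $|\widehat{\mu_{B^{(0)}}}(2a+b,a)|\ge\epsilon/2$. Take a regular $B^*=B^{(0)}_\lambda$ with $\lambda\in[\kappa/2,\kappa]$. Translation by an element of $(B^*)^2$ changes $\mu_{B^{(0)}}$ by $O(\kappa r)=o(\epsilon)$ in $L^1$. So $e_p((2a+b)v)$ and $e_p(av)$ are $1+o(1)$ for all $v\in B^*$, and hence so is $e_p(bv)$. Thus $(b,a)$ lies in the set $\Omega$ of $B^*$. By \eqref{flatness} with $j=2$, these terms contribute
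\begin{align*}
\ll\beta^2(\beta m)^{1/2}(\epsilon\beta^2m)^{1/2}=\epsilon^{1/2}\beta^{7/2}m.
\end{align*}
Since $\epsilon=c_0\beta$, we obtain $|\Lambda(f_0,f_1,g_2,f_0)|\ll c_0^{1/2}\beta^4m$. This contradicts \eqref{lower} if $c_0$ is small enough.
\end{proof}

\end{document}
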